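\documentclass[10pt]{amsart}

\usepackage{amsmath, amsthm, amssymb}
\usepackage[colorlinks=true, citecolor=blue]{hyperref}

\newtheorem*{cartan}{Theorem C}
\newtheorem*{landau}{Theorem L}
\newtheorem*{cond}{Condition~RA($\psi$)}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\theoremstyle{remark}
\newtheorem{remark}{Remark}[theorem]

\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\dist}{\mathrm{dist}}

\begin{document}

\title[The Baker--Gammel--Wills conjecture at almost every center]{Pad\'e approximants for functions of finite order -- The Baker--Gammel--Wills conjecture at almost every center}
\author{Claude}
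\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1961 G.A.~Baker, J.L.~Gammel, and J.G.~Wills conjectured that some subsequence of the diagonal Pad\'e approximants to a meromorphic function converges \emph{locally uniformly} away from the poles. D.S.~Lubinsky and V.I.~Buslaev refuted this for functions meromorphic in a disk. For a given function meromorphic in the whole plane, positive results have required either a special structure of the Taylor coefficients or extremely slow growth. We prove that for \emph{every} meromorphic function of finite order the conjecture is true, in the whole plane, at \emph{almost every center} of expansion. More generally, this holds in an arbitrary domain for functions whose best rational approximants of degree $n$ converge faster than $\exp\{-Cn(\log\log n)^2\}$ for every $C$. Under a somewhat faster rate, the exceptional centers form a set of Hausdorff dimension zero. The proof treats the Hankel determinants as functions of the center and uses them to locate indices without spurious poles.
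\end{abstract}

\maketitle

\section{Introduction}

Consider a function $f$ holomorphic in a domain $\Omega\subset\C$, and expand it around a point $a\in\Omega$, which we call the \emph{center}:
\begin{equation}
\label{f}
f(z)=f(a)+\sum_{k=0}^\infty m_k(a)(z-a)^{k+1}, \qquad m_k:=\frac{f^{(k+1)}}{(k+1)!}.
\end{equation}
For each $n$ there are polynomials $p_n$ and $q_n\not\equiv0$ of degree at most $n$ such that
\begin{equation}
\label{linsys}
R_n(z):=q_n(z)f(z)-p_n(z)=\mathcal{O}\left((z-a)^{2n+1}\right) \quad \mbox{as} \quad z\to a.
\end{equation}
The ratio $[n/n]_a:=p_n/q_n$ does not depend on their choice. It is the $n$-th \emph{diagonal Pad\'e approximant} to $f$ with center $a$.

If $f$ is meromorphic in $\C$, then $[n/n]_a\to f$ in measure and in capacity, as was shown by J.~Nuttall \cite{Nut70} and Ch.~Pommerenke \cite{Pom73}. A.A.~Gonchar \cite{Gon73} proved a similar result for functions that admit faster than geometric rational approximation. Uniform convergence is obstructed by \emph{spurious poles}, that is, poles of the approximants at places where $f$ is holomorphic. For instance, H.~Wallin \cite{Wal74} constructed an entire function whose diagonal approximants are unbounded at every point other than the center.

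Baker, Gammel, and Wills \cite{BGW61} expected that spurious poles can be avoided by skipping indices. In its usual form, their conjecture asserts that \emph{if $f$ is meromorphic in a disk and holomorphic at its center $a$, then a subsequence of $\{[n/n]_a\}$ converges to $f$ uniformly on those compact subsets of the disk that contain no poles of $f$.} Forty years later Lubinsky \cite{Lub03} found a counterexample among the Rogers--Ramanujan continued fractions, and Buslaev \cite{Bus02} found a hyperelliptic one. The first has a natural boundary and the second has branch points. Thus, neither concerns entire functions or functions meromorphic in the plane, see the survey \cite{Lub14}.

For the latter functions, uniform convergence has been established in three types of situations. The first relies on the structure of the coefficients, as for the P\'olya frequency series of R.J.~Arms and A.~Edrei \cite{AE70}. The second relies on decay like $q^{n^2}$ of the Taylor coefficients or of the errors of best rational approximation \cite{Lub85,Lub96}; entire functions with such coefficients have order zero. The third concerns generic functions: a strong form of the conjecture holds for a residual set in the space of entire functions \cite{Lub19}. To our knowledge, for a general entire function of exponential type it was not known that even one center with a uniformly convergent subsequence exists.

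Spurious poles are much better understood for functions with branch points, beginning with H.~Stahl's study of hyperelliptic functions \cite{St96}. A.I.~Aptekarev and M.L.~Yattselev \cite{AY15}, see also \cite{AY22}, described them for algebro-logarithmic branch points in generic position. They regard $q_n,R_n,q_{n-1},R_{n-1}$ as one matrix with known determinant and approximate it by patching together local solutions and a global solution built from theta functions. The spurious poles are then read off from a Jacobi inversion problem. The analysis succeeds along those indices for which certain values of the theta function stay away from zero, which is a quantitative form of \emph{normality}.

The purpose of this paper is to prove that \emph{the Baker--Gammel--Wills conjecture holds for every meromorphic function of finite order at almost every center.} As in \cite{AY15}, we obtain strong asymptotics along indices that are normal in a quantitative sense. There is no Riemann surface in our setting. The part of the theta function is played by the Hankel determinants, viewed as holomorphic functions of the center. The asymptotics come from local solutions of the three-term recurrence on intervals of indices.

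Several other ingredients have antecedents. Lubinsky \cite{Lub18} related spurious poles to degeneration of the interpolation problem as the nodes move. The equations of Section~\ref{ss:toda} form a non-isospectral Toda lattice, cf.\ \cite{BS94}. The gradient estimate of Lemma~\ref{lem:grad} is in the spirit of the Chern--Levine--Nirenberg inequality \cite{CLN69}. The induction of Section~\ref{s:AA} is modeled on the multiscale analysis of J.~Fr\"ohlich and T.~Spencer \cite{FS83}, with Cartan's estimate used as in \cite{BGS02}.

The results are stated in Section~\ref{s:main}. In Section~\ref{s:motion} we move the center and bound the recurrence coefficients; that section applies to any non-rational holomorphic function. Section~\ref{s:AA} contains the asymptotic analysis at a fixed center. In Section~\ref{s:conv} we estimate the remainders and complete the proofs.

\section{Main Results}
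\label{s:main}

Throughout, $f$ is holomorphic in a domain $\Omega\subset\C$. We assume that $f$ is not rational, since otherwise $[n/n]_a=f$ for large $n$. We write $\|\cdot\|_K$ for the supremum norm on $K$, and ``almost every'' refers to the area measure $dA$.

\subsection{Rapidly Approximable Functions}

For a compact set $K\subset\Omega$, let $\rho_n(K)$ be the infimum of $\|f-p/q\|_K$ over polynomials $p,q$ of degree at most $n$. The Gonchar--Walsh class, which is the natural class for convergence in capacity, is defined by $\rho_n(K)^{1/n}\to0$. We ask for slightly more.

\begin{cond}
For every compact set $K\subset\Omega$,
\[
\lim_{n\to\infty}\frac{\log\rho_n(K)}{n\psi(n)}=-\infty.
\]
\end{cond}

This condition will be used with
\[
\psi_1(n):=(\log\log n)^2 \quad \mbox{and} \quad \psi_2(n):=\log n\,\log\log n.
\]

\subsection{Hankel Determinants and Recurrence Coefficients}

Put $H_0:=1$ and $H_n:=\det[m_{i+j}]_{i,j=0}^{n-1}$. These functions are holomorphic in $\Omega$. The equality $H_n(a)=0$ means that a non-trivial linear combination of the $2n$ functions $z^k$, $z^kf(z)$, $0\leq k<n$, vanishes at $a$ to order at least $2n$, that is, that their Wronskian vanishes at $a$. These functions are linearly independent, and so $H_n\not\equiv0$.

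We call a center $a$ \emph{normal} if $H_n(a)\neq0$ for all $n$. For such a center we set $w:=z-a$ and normalize $q_n(a)=1$. The classical theory of continued fractions gives
\begin{equation}
\label{Fn}
R_n=\gamma_nw^{2n+1}F_n, \qquad \gamma_n:=\frac{H_{n+1}(a)}{H_n(a)},
\end{equation}
where $F_n$ is holomorphic in $\Omega$ and $F_n(a)=1$. Moreover, $q_0=1$, $q_1=1-\alpha_0w$, and both $y_n=q_n$ and $y_n=R_n$ satisfy
\begin{equation}
\label{rec}
y_{n+1}=(1-\alpha_nw)y_n-\beta_nw^2y_{n-1}, \qquad \beta_n:=\gamma_n/\gamma_{n-1}, \quad n\geq1,
\end{equation}
with some constants $\alpha_n=\alpha_n(a)$. The determinant of the matrix formed by two consecutive denominators and remainders is
\begin{equation}
\label{det}
q_nR_{n-1}-q_{n-1}R_n=\gamma_{n-1}w^{2n-1}, \quad \mbox{that is,} \quad q_nF_{n-1}-\beta_nw^2q_{n-1}F_n=1.
\end{equation}

The recurrence coefficients blow up as an index becomes non-normal. We measure this by
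\begin{equation}
\label{nu}
\lambda_j:=\log\big(2+|\alpha_{j-1}|+|\beta_j|\big) \quad \mbox{and} \quad \nu_l:=\lambda_1+\cdots+\lambda_l.
\end{equation}
Neither of the next two propositions requires Condition~RA.

\begin{proposition}
\label{prop:crude}
There is a set $\EE\subset\Omega$ of Hausdorff dimension zero such that each $a\in\Omega\setminus\EE$ is normal and satisfies
\begin{equation}
\label{crude}
\lambda_j\leq C(a)\log(2+j+\delta_j), \qquad \delta_j:=\max_{0\leq i<j}\log^+\frac1{|\gamma_i|}, \quad j\geq1.
\end{equation}
\end{proposition}

Denote by $\Omega_0$ the set of those $a\in\Omega\setminus\EE$ for which $\log|\gamma_j|\geq-j\log^5j$ for all large $j$. By \eqref{crude},
\begin{equation}
\label{NlogN}
\nu_N=\mathcal{O}(N\log N), \qquad a\in\Omega_0.
\end{equation}
This is too weak for functions of positive order, for which $-\log\rho_N$ may itself be of size $N\log N$. However, much more is true almost everywhere.

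\begin{proposition}
\label{prop:fine}
For almost every $a\in\Omega_0$ there are infinitely many $N$ such that $\nu_N\leq11N\log\log N$.
\end{proposition}

\subsection{Dominated Centers}

The following property says that the decay of the remainders outweighs all the near failures of normality.

\begin{definition}
\label{def:dom}
A normal center $a$ is called \emph{dominated} if for every compact set $K\subset\Omega$ there is a sequence of pairs $(L,\Lambda)$, where $L\geq1$ is an integer and $\Lambda\to\infty$, along which
\begin{equation}
\label{dom}
\|R_L\|_K\leq e^{-\Lambda} \quad \mbox{and} \quad \nu_L\log\log\Lambda=o(\Lambda).
\end{equation}
\end{definition}

\begin{proposition}
\label{prop:dom}
If $a$ is dominated, then there is an infinite set $\N_a\subset\N$ such that
\begin{equation}
\label{conv}
\lim_{\N_a\ni n\to\infty}\big\|f-[n/n]_a\big\|_K^{1/n}=0
\end{equation}
for every compact set $K\subset\Omega$, and
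\begin{equation}
\label{SA}
q_n(z)R_{n-1}(z)=\big(1+o(1)\big)\gamma_{n-1}(z-a)^{2n-1}, \qquad \N_a\ni n\to\infty,
\end{equation}
where $o(1)$ is locally uniform in $\Omega$.
\end{proposition}

\subsection{Main Theorem}

\begin{theorem}
\label{thm:main}
Let $f$ be holomorphic in a domain $\Omega\subset\C$ and not rational.
\begin{itemize}
\item[(i)] If $f$ satisfies Condition~{\rm RA($\psi_1$)}, then almost every $a\in\Omega$ is dominated.
\item[(ii)] If $f$ satisfies Condition~{\rm RA($\psi_2$)}, then every $a\in\Omega$ outside of a set of Hausdorff dimension zero is dominated.
\end{itemize}
For each of these centers, a subsequence of $\{[n/n]_a\}$ converges to $f$ locally uniformly in $\Omega$ and satisfies \eqref{conv} and \eqref{SA}.
\end{theorem}

\begin{remark}
Formula \eqref{SA} says that the first term in \eqref{det} accounts for the whole determinant. In particular, on a given compact subset of $\Omega$ and for large $n\in\N_a$, the approximant $[n/n]_a$ has no poles and $R_{n-1}$ has no zeros other than $a$. The set $\N_a$ may depend on $a$.
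\end{remark}

Let $T(r,f)$ denote the Nevanlinna characteristic of $f$.

\begin{corollary}
\label{cor:main}
Let $f$ be a meromorphic function in $\C$ of finite order or, more generally, such that
\begin{equation}
\label{growth}
\log\log T(r,f)=o\big(\sqrt{\log r}\big) \quad \mbox{as} \quad r\to\infty.
\end{equation}
Then for almost every $a\in\C$ a subsequence of $\{[n/n]_a\}$ converges to $f$ uniformly on each compact subset of $\C$ that contains no poles of $f$. If $\log T(r,f)=o(\log r/\log\log r)$, then the exceptional centers form a set of Hausdorff dimension zero.
\end{corollary}

\begin{remark}
No regularity of the coefficients, zeros, or poles is assumed. The corollary applies, for example, to all entire functions of exponential type, to all elliptic functions, and to the gamma and Riemann zeta functions.
\end{remark}

\begin{remark}
Two things are not proved here. First, the result says nothing about a center prescribed in advance, unless \eqref{dom} can be checked there. Second, we do not reach the whole Gonchar--Walsh class, and hence not all entire functions. One factor $\log\log n$ in $\psi_1$ comes from Proposition~\ref{prop:fine}, and the other from the number of steps in Section~\ref{ss:descent}.
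\end{remark}

\section{Motion of the Center}
\label{s:motion}

In this section we prove Propositions~\ref{prop:crude} and~\ref{prop:fine}. A prime denotes differentiation with respect to $a$.

\subsection{Toda Equations}
\label{ss:toda}

Set $s_0:=0$ and, for $n\geq1$,
\begin{equation}
\label{se}
s_n:=\sum_{i=0}^{n-1}\alpha_i \quad \mbox{and} \quad e_n:=s_n^\prime-\sum_{i=0}^{n-1}\alpha_i^2.
\end{equation}
These are meromorphic functions of $a\in\Omega$.

\begin{lemma}
\label{lem:toda}
It holds that
\begin{equation}
\label{toda1}
\frac{\gamma_n^\prime}{\gamma_n}=2(n+1)\alpha_n+2s_n, \qquad \frac{H_n^\prime}{H_n}=2ns_n, \qquad n\geq0,
\end{equation}
and
\begin{equation}
\label{toda2}
\beta_n=\frac{e_n}{2n+1}-\frac{2}{4n^2-1}\sum_{k=1}^{n-1}e_k, \qquad n\geq1.
\end{equation}
\end{lemma}

\begin{proof}
Define a linear functional on polynomials in $x$ by $\LL(x^k):=m_k(a)$. The polynomials $\pi_n(x):=x^nq_n(a+1/x)$ are monic and orthogonal with respect to $\LL$, with $\LL(\pi_n^2)=\gamma_n$ and $\LL(x\pi_n^2)=\alpha_n\gamma_n$. By \eqref{rec}, $\pi_n$ is the characteristic polynomial of a tridiagonal matrix. Taking traces of this matrix and of its square, we see that the sum of the zeros of $\pi_n$ is $s_n$ and the sum of their squares is
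\[
t_n:=\sum_{i=0}^{n-1}\alpha_i^2+2\sum_{i=1}^{n-1}\beta_i.
\]
Expanding $\partial_x\pi_n/\pi_n$ at infinity, we get
\begin{equation}
\label{x2}
x^2\partial_x\pi_n=(nx+s_n)\pi_n+t_nx^{n-1}+\mbox{lower order terms}.
\end{equation}
Since $m_k^\prime=(k+2)m_{k+1}$, any polynomial $P$ with coefficients depending on $a$ satisfies
\[
\LL(P)^\prime=\LL(P^\prime)+\LL\big(x^2\partial_xP+2xP\big).
\]

Take $P=\pi_n^2$. As $\deg\pi_n^\prime<n$, orthogonality and \eqref{x2} give the first formula in \eqref{toda1}. Its right-hand side equals $2(n+1)s_{n+1}-2ns_n$, so summation gives the second one.

Now take $P=\pi_n\pi_{n-1}$. Since $\pi_n^\prime=-s_n^\prime x^{n-1}+\cdots$, we obtain
\[
0=-s_n^\prime\gamma_{n-1}+(n\gamma_n+t_n\gamma_{n-1})+(n-1)\gamma_n+2\gamma_n.
\]
Hence, $s_n^\prime=(2n+1)\beta_n+t_n$. With $\Sigma_n:=\beta_1+\cdots+\beta_n$, this reads
\[
e_n=(2n+1)\beta_n+2\Sigma_{n-1}=(2n+1)\Sigma_n-(2n-1)\Sigma_{n-1}.
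\]
The second expression shows that $(2n-1)\Sigma_{n-1}=e_1+\cdots+e_{n-1}$, and then the first one yields \eqref{toda2}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:crude}}
\label{ss:crude}

We use a lemma of Landau, see \cite[Sec.~3.9, Lemma~$\alpha$]{Tit86}.

\begin{landau}
Let $g$ be holomorphic in $|z-z_0|\leq r$ and satisfy $|g|<e^M|g(z_0)|$ there, where $M>1$. Then
\[
\bigg|\frac{g^\prime(z)}{g(z)}-\sum_\zeta\frac1{z-\zeta}\bigg|\leq\frac{CM}r \quad \mbox{for} \quad |z-z_0|\leq\frac r4,
\]
where $\zeta$ runs over the zeros of $g$ in $|z-z_0|\leq r/2$ and $C$ is an absolute constant.
\end{landau}

Cover $\Omega$ by countably many open disks $\D$ such that the closure of the concentric disk $13\D$ lies in $\Omega$, and fix one of them. By Cauchy's estimates, $|m_k|\leq C^{k+1}$ on $13\D$, and so $\log|H_n|\leq C_0n^2$ there. For $n\geq1$, put
\[
M_n:=C_0n^2+n+1-\max_{\overline\D}\log|H_n|.
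\]
Since $H_n=\gamma_0\cdots\gamma_{n-1}$, it holds for every normal $a\in\D$ that
\begin{equation}
\label{Mn}
n+1\leq M_n\leq C_0n^2+n+1+n\delta_n(a).
\end{equation}

Apply Theorem~L and Jensen's formula to $H_n$, with $z_0$ a point where the above maximum is attained and $r$ equal to twelve radii of $\D$. We get
\begin{equation}
\label{logder}
2ns_n(a)=\frac{H_n^\prime(a)}{H_n(a)}=\sum_{\zeta\in Z_n}\frac1{a-\zeta}+g_n(a).
\end{equation}
Here $Z_n$ consists of at most $CM_n$ points, counted with multiplicities, and contains all the zeros of $H_n$ in $2\D$. Moreover, $|g_n|\leq CM_n$ in $2\D$, and hence $|g_n^\prime|\leq CM_n$ in $\D$.

Let $\EE_\kappa$, $\kappa\in\N$, be the set of $a\in\D$ such that $\dist(a,Z_n)<M_n^{-\kappa}$ for infinitely many $n$. By \eqref{Mn}, the series $\sum_nM_n^{1-\kappa t}$ converges when $\kappa t>2$. Thus, the dimension of $\EE_\kappa$ is at most $2/\kappa$. Let $\EE$ be the union, over all the disks, of the sets $\bigcap_\kappa\EE_\kappa$ and $\bigcup_nZ_n$. It has dimension zero.

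If $a\in\D\setminus\EE$, then $a$ is normal and, for some $\kappa=\kappa(a)$,
\begin{equation}
\label{distZ}
\dist(a,Z_n)\geq M_n^{-\kappa} \quad \mbox{for all} \quad n\geq1.
\end{equation}
Therefore, $|s_n|+|s_n^\prime|\leq CM_n^{1+2\kappa}$ by \eqref{logder}. It now follows from \eqref{se} and \eqref{toda2} that $|\alpha_{j-1}|+|\beta_j|$ is bounded by a fixed power of $\max_{n\leq j}M_n$. Together with \eqref{Mn}, this proves \eqref{crude}. \qed

\subsection{Proof of Proposition~\ref{prop:fine}}

Fix one of the disks $\D$. For $\kappa\in\N$, let $E=E(\kappa)$ be the set of normal $a\in\D$ such that
\begin{equation}
\label{E}
\big|\log|\gamma_{j-1}|\big|\leq\kappa j\log^5(j+1), \quad |\beta_j|\leq(j+1)^\kappa, \quad \dist(a,Z_j)\geq(j+1)^{-\kappa}
\end{equation}
for all $j\geq1$. By \eqref{crude}, \eqref{Mn}, and \eqref{distZ}, these sets cover $\Omega_0\cap\D$. Hence, it is enough to consider one non-empty set $E$. Constants below may depend on it. Notice that $M_j\leq Cj^2\log^5(j+1)$ by \eqref{Mn}.

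The sum in \eqref{logder} may have about $n^2$ terms, so termwise estimates only show that $\alpha_n$ is of size $n$. The next lemma captures the cancellation between the zeros of $H_n$ and those of $H_{n+1}$.

\begin{lemma}
\label{lem:grad}
For $N\geq2$ it holds that
\begin{equation}
\label{grad}
\sum_{j=0}^{N-1}\int_E\left|\frac{\gamma_j^\prime}{\gamma_j}\right|^2dA\leq CN^3\log^{10}N.
\end{equation}
\end{lemma}

\begin{proof}
Put $b:=1+\kappa\log(N+1)$ and
\[
u_j:=\log|H_j|-b\,j(j-1)/2, \qquad v_j:=u_{j+1}-u_j=\log|\gamma_j|-bj.
\]
Let $O$ be the open set of those $a\in\D$ at which $H_1\cdots H_N\neq0$ and $v_0>v_1>\cdots>v_{N-1}$. Since $v_j-v_{j-1}=\log|\beta_j|-b$, it follows from \eqref{E} that $E\subset O$. Furthermore, $|v_j|\leq\Theta:=CN\log^5N$ on $E$ for $j<N$.

For $|t|\leq\Theta$, consider the Legendre transform
\[
\Psi_t:=\max_{0\leq j\leq N}(u_j-jt).
\]
This function is subharmonic in $2\D$. As $u_0=0$, it satisfies $0\leq\Psi_t\leq C_0N^2+N\Theta$ there. Testing against a fixed cutoff function, we see that the positive measure $\Delta\Psi_t$ has mass at most $CN\Theta$ in $\D$.

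Suppose that $a\in O$ and $v_j(a)=t$. The increments $v_i(a)-t$ are positive for $i<j$ and negative for $i>j$. Thus, the maximum defining $\Psi_t(a)$ is attained exactly at the indices $j$ and $j+1$, and
\[
\Psi_t=u_j-jt+\max\{v_j-t,0\}
\]
near $a$, where $u_j$ and $v_j$ are harmonic. Discard the countably many $t$ that are critical values of some $v_j$. For the remaining $t$, the measure $\Delta\Psi_t$ equals $|\nabla v_j|\,ds$ on the curve $O\cap\{v_j=t\}$, where $ds$ is the arclength. These curves are disjoint for different $j$ by the definition of $O$. Hence,
\[
\sum_{j=0}^{N-1}\int_{O\cap\{v_j=t\}}|\nabla v_j|\,ds\leq CN\Theta.
\]
Integrating over $|t|\leq\Theta$ and using the coarea formula, we get $\sum_j\int_E|\nabla v_j|^2dA\leq CN\Theta^2$. This is \eqref{grad}, because $|\nabla v_j|=|\gamma_j^\prime/\gamma_j|$.
\end{proof}

By \eqref{toda1}, $2js_j=\sum_{i<j}\gamma_i^\prime/\gamma_i$. So, \eqref{grad} and the Cauchy--Schwarz inequality give
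\[
\int_E|s_j|^2dA\leq Cj^2\log^{10}(j+1).
\]
It also follows from \eqref{toda1} that $|\alpha_j|^2\leq2(j+1)^{-2}\big(|\gamma_j^\prime/\gamma_j|^2+|s_j|^2\big)$. Applying \eqref{grad} on dyadic blocks of indices, we obtain
\begin{equation}
\label{alpha}
\sum_{j=0}^{N-1}\int_E|\alpha_j|^2dA\leq CN\log^{10}(N+1), \qquad N\geq1.
\end{equation}

Next, $\int_E|a-\zeta|^{-2}dA\leq C\log(j+1)$ for $\zeta\in Z_j$ by the last inequality in \eqref{E}. Differentiating \eqref{logder}, we deduce that
\[
\int_E|s_j^\prime|\,dA\leq Cj^{-1}M_j\log(j+1)\leq Cj\log^6(j+1).
\]
Together with \eqref{alpha}, this gives $\int_E|e_j|\,dA\leq Cj\log^{10}(j+1)$. Then $\int_E|\beta_j|\,dA\leq C\log^{10}(j+1)$ by \eqref{toda2}. Altogether,
\[
\int_E\frac1{N\log^{10}N}\sum_{j=1}^N\big(2+|\alpha_{j-1}|+|\beta_j|\big)\,dA\leq C, \qquad N\geq2.
\]
By Fatou's lemma, the integrand has finite lower limit at almost every $a\in E$. For such $a$, concavity of the logarithm yields $\nu_N\leq N\log\big(C(a)\log^{10}N\big)$ for infinitely many $N$. This proves Proposition~\ref{prop:fine}. \qed

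\section{Asymptotic Analysis}
\label{s:AA}

In this section we prove Proposition~\ref{prop:dom}. The normal center $a$ is now fixed, and all functions are functions of $z=a+w$.

\subsection{Local Solutions}

For $0\leq i<l$, let $T_{i,l}$ be the determinant of the tridiagonal matrix with diagonal entries $1-\alpha_jw$, $i\leq j<l$, superdiagonal entries $w$, and subdiagonal entries $\beta_jw$, $i<j<l$. Put also $T_{i,i}:=1$ and $T_{i,i-1}:=0$. Then $T_{i,l}$ solves \eqref{rec} as a function of $l$, and $T_{0,l}=q_l$. For $i\leq l$ we have
\begin{equation}
\label{Tbound}
T_{i,l}(a)=1 \quad \mbox{and} \quad |T_{i,l}|\leq\prod_{j=i+1}^l\big(1+|\alpha_{j-1}w|\big)\big(1+|\beta_jw^2|\big).
\end{equation}
Further, with the convention that an empty product equals one, set
\[
B_{i,l}:=\prod_{j=i}^l\big(\beta_jw^2\big) \quad \mbox{and} \quad G_j:=q_jF_j.
\]
The functions $G_j$ are holomorphic in $\Omega$. The following resolvent identity relates their values inside an interval of indices to those at its ends.

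\begin{lemma}
\label{lem:local}
Let $1\leq i\leq l$, $T:=T_{i,l}$, and $X:=B_{i,l}q_{i-1}F_l$. Then
\begin{equation}
\label{quad}
X(X+T)=B_{i,l}G_{i-1}G_l,
\end{equation}
and for $i\leq m<l$ it holds that
\begin{equation}
\label{res}
T^2G_m=T_{i,m}T_{m+1,l}(T+2X)+T_{i,m}^2B_{m+1,l}G_l+T_{m+1,l}^2B_{i,m}G_{i-1}.
\end{equation}
\end{lemma}

\begin{proof}
The expression $(q_lR_{i-1}-q_{i-1}R_l)/(\gamma_{i-1}w^{2i-1})$ solves \eqref{rec} as a function of $l$. It vanishes for $l=i-1$, and it equals one for $l=i$ by \eqref{det}. Hence, it coincides with $T_{i,l}$. That is, $q_lF_{i-1}=T+X$, which implies \eqref{quad}.

Any solution of \eqref{rec} satisfies
\[
Ty_m=T_{i,m}y_l+B_{i,m}T_{m+1,l}y_{i-1}, \qquad i-1\leq m\leq l.
\]
Indeed, expansion of $T_{m,l}$ along the first row shows that $B_{i,m}T_{m+1,l}$ solves \eqref{rec} in $m$. So does the difference of the two sides above, and it vanishes at $m=i-1$ and $m=l$. Since $T\not\equiv0$, this difference is zero. Taking $y=q$ and $y=R$ and using \eqref{Fn}, we get
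\[
Tq_m=T_{i,m}q_l+B_{i,m}T_{m+1,l}q_{i-1}, \qquad TF_m=T_{i,m}B_{m+1,l}F_l+T_{m+1,l}F_{i-1}.
\]
The product of these two equalities is \eqref{res}.
\end{proof}

To divide by $T$, we use Cartan's minimum modulus estimate \cite[Ch.~I, Thm.~11]{Lev80}.

\begin{cartan}
Let $g$ be holomorphic in $|w|\leq2er$, $g(0)=1$, and $0<\tau\leq1$. Then
\[
\log|g(w)|\geq-\left(2+\log\frac{3e}{2\tau}\right)\max_{|\zeta|=2er}\log|g(\zeta)|
\]
for $|w|\leq r$ outside of a union of disks whose radii add up to at most $4\tau r$.
\end{cartan}

\subsection{Choice of the Index}
\label{ss:index}

Let $a$ be dominated, and let $K\subset\Omega$ be a connected compact set that contains $a$ in its interior. Denote by $K^t$ the closed $t$-neighborhood of $K$. Fix $\eta\in(0,1)$ such that $K^{2\eta}\subset\Omega$, and $r\geq1$ such that $|w|\leq r$ on $K^{2\eta}$.

Take the pairs $(L,\Lambda)$ of Definition~\ref{def:dom} for the set $K^{2\eta}$, and put $\varepsilon:=\nu_L/\Lambda$. Then
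\begin{equation}
\label{eps}
\varepsilon\log\log\Lambda\to0 \quad \mbox{and} \quad 1\leq L\leq2\varepsilon\Lambda,
\end{equation}
because $\lambda_j\geq\log2$. In the rest of this section, constants do not depend on the pair, and $\Lambda$ is assumed to be large.

The maximum principle applied to $\gamma_LF_L=R_L/w^{2L+1}$, together with \eqref{Tbound} for $q_L$, gives
\begin{equation}
\label{top}
\|\gamma_LG_L\|_{K^{2\eta}}\leq e^{-\Lambda+C\varepsilon\Lambda}.
\end{equation}
Since $G_L(a)=1$ and $\gamma_L=\gamma_0\beta_1\cdots\beta_L$, it follows that $\sum_{j=1}^L\log^+(1/|\beta_j|)\geq\Lambda/2$.

Let $j_0$ be the first index at which the partial sums of this sum reach $\Lambda/2$. Define weights $\mu_1,\ldots,\mu_L$ by $\mu_j:=\log^+(1/|\beta_j|)$ for $j<j_0$ and $\mu_j:=0$ for $j>j_0$, with $\mu_{j_0}$ chosen so that
\[
\sum_{j=1}^L\mu_j=\Lambda/2=:8x_0.
\]
Thus, $|\beta_j|\leq e^{-\mu_j}$ whenever $\mu_j>0$, and $|\beta_j|\leq e^{\lambda_j-\mu_j}$ for all $j$. Put also $\sigma_j:=\lambda_j+\lambda_{j+1}$ for $j<L$ and $\sigma_L:=\lambda_L$. We view $\mu$ and $\sigma$ as measures on $\{1,\ldots,L\}$. The total mass of $\sigma$ is at most $2\nu_L=32\varepsilon x_0$.

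\begin{lemma}
\label{lem:index}
There is an index $n\in\{1,\ldots,L\}$ such that
\begin{equation}
\label{middle}
\frac{\mu_n}2+\sum_{j<n}\mu_j\geq x_0, \qquad \frac{\mu_n}2+\sum_{j>n}\mu_j\geq x_0,
\end{equation}
and, for every interval $I\subset\{1,\ldots,L\}$ containing $n$,
\begin{equation}
\label{maximal}
\sigma(I)\leq64\varepsilon\mu(I).
\end{equation}
\end{lemma}

\begin{proof}
The indices that violate a given inequality in \eqref{middle} have $\mu$-mass at most $2x_0$. From the intervals that violate \eqref{maximal}, select a subfamily with the same union that covers each point at most twice. This union has $\mu$-mass at most $2\cdot32\varepsilon x_0/(64\varepsilon)=x_0$. We have excluded mass at most $5x_0$ out of $8x_0$.
\end{proof}

Fix such an $n$. Inequality \eqref{maximal} is our quantitative form of normality. For $I=\{n\}$ it gives
\begin{equation}
\label{mun}
\mu_n\geq1/(128\varepsilon).
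\end{equation}
In particular, $n\leq j_0$. Set $\theta:=e^{-\mu_n/2}$ and, for $1\leq i\leq n\leq l\leq L$, define
\[
\begin{array}{lll}
\displaystyle \mu^-(i):=\frac{\mu_n}2+\sum_{j=i}^{n-1}\mu_j, \quad & b_i^-:=\theta wB_{i,n-1}, & U_i:=b_i^-G_{i-1}, \medskip \\
\displaystyle \mu^+(l):=\frac{\mu_n}2+\sum_{j=n+1}^l\mu_j, \quad & b_l^+:=\theta^{-1}\beta_nwB_{n+1,l}, \quad & V_l:=b_l^+G_l.
\end{array}
\]
Then $B_{i,l}=b_i^-b_l^+$, and \eqref{quad} becomes
\begin{equation}
\label{quad1}
X(X+T)=U_iV_l.
\end{equation}

We claim that
\begin{equation}
\label{start}
|U_1|,\,|V_L|\leq e^{-x_0/2} \quad \mbox{on} \quad K^{2\eta}.
\end{equation}
Indeed, $G_0$ is a fixed function and $|b_1^-|\leq r^{2L}e^{-x_0+\nu_L}$ by \eqref{middle}. This settles the case of $U_1$. Next,
\[
V_L=w^{2(L-n)+1}\frac{\gamma_LG_L}{\theta\gamma_{n-1}},
\]
and $\theta|\gamma_{n-1}|\geq|\gamma_0|e^{-\Lambda/2}$ since $n\leq j_0$. Hence, $|V_L|\leq e^{-\Lambda/2+C\varepsilon\Lambda}$ by \eqref{top}.

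\subsection{Descent Through the Scales}
\label{ss:descent}

We now shrink the interval $[1,L]$ to the point $n$. Put $x_k:=2^{-k}x_0$ and $(i_0,l_0):=(1,L)$. For $k\geq1$, let $i_k$ be the largest $i\leq n$ with $\mu^-(i)\geq x_k$, and let $l_k$ be the smallest $l\geq n$ with $\mu^+(l)\geq x_k$. These indices exist by \eqref{middle}, and the intervals $[i_k,l_k]$ are nested.

Let $S$ be the first $k\geq1$ such that $x_k\leq\mu_n/2$. Then, by \eqref{mun},
\begin{equation}
\label{S}
i_S=l_S=n, \qquad S\leq\log_2\Lambda, \qquad x_S\geq\min\{x_1,\mu_n/4\}\to\infty.
\end{equation}

\begin{lemma}
\label{lem:descent}
For $0\leq k\leq S$ it holds that $|U_{i_k}|,|V_{l_k}|\leq e^{-x_k/2}$ on $K^{t_k}$, where $t_k:=2\eta-k\eta/S$.
\end{lemma}

\begin{proof}
The case $k=0$ is \eqref{start}. Assume the claim for some $k<S$. Write $x,i,l$ for $x_k,i_k,l_k$, and let $T$ and $X$ be as in Lemma~\ref{lem:local}.

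First, we check that
\begin{equation}
\label{cost}
1+\sum_{j=i+1}^l\lambda_j\leq C\varepsilon x.
\end{equation}
For $k=0$ this holds because $\log2\leq\nu_L=16\varepsilon x_0$. For $1\leq k<S$ we have $x>\mu_n/2$, and so $i<n<l$. The interval $I:=[i+1,l-1]$ contains $n$ and satisfies
\[
\mu(I)=\mu^-(i+1)+\mu^+(l-1)<2x.
\]
The sum in \eqref{cost} lies between $\log2$ and $\sigma(I)$. Thus, \eqref{cost} follows from \eqref{maximal}.

By \eqref{cost}, $l-i+1\leq C\varepsilon x$. By \eqref{cost} and \eqref{Tbound}, the polynomials $T$, $T_{i,m}$, and $T_{m+1,l}$, $i\leq m<l$, are bounded by $e^{C\varepsilon x}$ for $|w|\leq2er$. Moreover, \eqref{quad1} and the induction hypothesis imply that $|X|\leq|T|+1$ on $K^{t_k}$.

If $l_{k+1}=l$, the bound for $V_{l_{k+1}}$ is already known. Otherwise, take $m=l_{k+1}$ and multiply \eqref{res} by $b_m^+$:
\[
T^2V_m=b_m^+T_{i,m}T_{m+1,l}(T+2X)+T_{i,m}^2V_l+T_{m+1,l}^2(b_m^+)^2U_i.
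\]
Here $|b_m^+|\leq e^{-\mu^+(m)+C\varepsilon x}\leq e^{-x/2+C\varepsilon x}$ for $|w|\leq r$.

Likewise, if $i_{k+1}=i$, the bound for $U_{i_{k+1}}$ is known. Otherwise, take $m=i_{k+1}-1$ and multiply \eqref{res} by $b_{m+1}^-$:
\[
T^2U_{m+1}=b_{m+1}^-T_{i,m}T_{m+1,l}(T+2X)+T_{i,m}^2(b_{m+1}^-)^2V_l+T_{m+1,l}^2U_i.
\]
Here $|b_{m+1}^-|\leq e^{-x/2+C\varepsilon x}$. Thus, in both cases the function $W$ to be estimated is holomorphic in $\Omega$ and satisfies
\[
|T^2W|\leq e^{-x/2+C\varepsilon x} \quad \mbox{on} \quad K^{t_k}.
\]

Apply Theorem~C to $T$ with $\tau=\eta/(9rS)$. In view of \eqref{S}, we get
\[
\log|T|\geq-C\varepsilon x\log\log\Lambda
\]
for $|w|\leq r$ outside of disks whose diameters add up to less than $\eta/S$. Every point of $K^{t_{k+1}}$ is the center of a circle of radius less than $\eta/S$ that misses these disks. This circle and its interior lie in $K^{t_k}$. By the maximum principle and \eqref{eps},
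\[
|W|\leq\exp\big\{-x/2+C\varepsilon x\log\log\Lambda\big\}\leq e^{-x/4}=e^{-x_{k+1}/2} \quad \mbox{on} \quad K^{t_{k+1}}.
\]
The constants do not depend on $k$, so the induction is complete.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:dom}}

Put $Y:=\beta_nw^2q_{n-1}F_n$. Lemma~\ref{lem:descent} with $k=S$ and \eqref{quad1} with $i=l=n$ show that
\[
|Y(Y+1)|\leq e^{-x_S}<1/4 \quad \mbox{on} \quad K^\eta.
\]
Hence, $|Y|\neq1/2$ there. As $K^\eta$ is connected and $Y(a)=0$, we have $|Y|<1/2$ on $K^\eta$. It now follows from \eqref{det} that
\begin{equation}
\label{final1}
\|q_nF_{n-1}-1\|_{K^\eta}=\|Y\|_{K^\eta}\leq2e^{-x_S}.
\end{equation}

In particular, $q_n$ has no zeros in $K^\eta$. Since $q_n(a)=1$, it is a product of at most $n$ factors $(z-\zeta)/(a-\zeta)$, each of modulus at least $\eta/(r+\eta)$ on $K$. Furthermore,
\[
f-[n/n]_a=\frac{\gamma_nw^{2n+1}F_n}{q_n}=\frac{\theta\gamma_{n-1}w^{2n}V_n}{q_n^2},
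\]
and $\theta|\gamma_{n-1}|\leq|\gamma_0|e^{-x_0+\nu_L}$ by \eqref{middle}. As $|V_n|\leq1$ on $K$ and $n\leq2\varepsilon\Lambda$, we obtain
\begin{equation}
\label{final2}
\big\|f-[n/n]_a\big\|_K\leq e^{-x_0/2}=e^{-\Lambda/32}\leq e^{-n/(64\varepsilon)}.
\end{equation}
Since $f$ is not rational, \eqref{final2} forces $n\to\infty$ as $\Lambda\to\infty$.

Finally, exhaust $\Omega$ by sets $K_1\subset K_2\subset\cdots$ of the type considered in Section~\ref{ss:index}. By \eqref{final1} and \eqref{final2}, there are indices $n_1<n_2<\cdots$ such that both $\|q_nF_{n-1}-1\|_{K_j}$ and $\|f-[n/n]_a\|_{K_j}^{1/n}$ are less than $1/j$ for $n=n_j$. The set $\N_a:=\{n_j\}$ has the required properties. \qed

\section{Uniform Convergence of Pad\'e Approximants}
\label{s:conv}

\subsection{Estimates of the Remainders}

Fix a normal center $a$. For a polynomial $q$, put $\|q\|:=\max_{|w|\leq1}|q|$. By \eqref{Tbound},
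\begin{equation}
\label{qnorm}
\|q_l\|\leq e^{2\nu_l}.
\end{equation}
Recall that, by the Bernstein--Walsh inequality, the maxima of a polynomial of degree at most $N$ over two fixed disks differ by a factor of at most $C^N$.

\begin{lemma}
\label{lem:rem}
Let $K$ and $K_1$ be compact subsets of $\Omega$, with $K$ in the interior of $K_1$. There are a constant $C$ and a compact set $K^*\subset\Omega$ such that the following holds for all $N\geq1$.
\begin{itemize}
\item[(i)] If $g$ is holomorphic in $\Omega$ and $\deg q\leq N$, then $\|q\|\,\|g\|_K\leq C^N\|qg\|_{K_1}$.
\item[(ii)] $\|R_N\|_K\leq C^N\|q_N\|\rho_N(K^*)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Choose $\eta>0$ with $K^\eta\subset K_1$, and let $z\in K$. On the circle $|t-z|=\eta$, the geometric mean of $|g|$ is at least $|g(z)|$. The geometric mean of $|q|$ is at least $2^{-N}$ times its maximum on this circle, and hence at least $C^{-N}\|q\|$. The product of the two means does not exceed $\|qg\|_{K_1}$.

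(ii) Let $K^*\subset\Omega$ be the closure of a bounded open set with piecewise smooth boundary that contains $K_1\cup\{a\}$. Let $p/q$ be a best approximant of degree at most $N$ to $f$ on $K^*$, and write
\[
qR_N=q_N(qf-p)+(q_Np-qp_N).
\]
Cauchy's formula for $qR_N/w^{2N+1}$ gives
\[
(qR_N)(z)=\frac{(z-a)^{2N+1}}{2\pi i}\int_{\partial K^*}\frac{q_N(t)(qf-p)(t)}{(t-a)^{2N+1}(t-z)}\,dt, \qquad z\in K_1.
\]
The polynomial $q_Np-qp_N$ does not contribute, because the corresponding integrand is rational, has all its poles inside $K^*$, and is $\mathcal{O}(t^{-2})$ at infinity. Thus, $\|qR_N\|_{K_1}\leq C^N\|q_N\|\,\|q\|\rho_N(K^*)$. It remains to apply (i).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Let $\psi$ be $\psi_1$ in part (i) and $\psi_2$ in part (ii). By Propositions~\ref{prop:crude} and~\ref{prop:dom}, we only need to verify \eqref{dom} for almost every, respectively every, $a\in\Omega\setminus\EE$. Let $K\subset\Omega$ be compact.

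\smallskip

\emph{Case 1: $a\in\Omega_0$.} In part (i) we discard the null set of Proposition~\ref{prop:fine}, which does not depend on $K$. In part (ii) we use \eqref{NlogN}. In either case,
\[
\nu_N\log\log N=\mathcal{O}\big(N\psi(N)\big)
\]
along an infinite sequence of $N$. By Condition~RA($\psi$), there are numbers $\omega_N\leq N$ such that $\omega_N/\psi(N)\to\infty$ and $\rho_N(K^*)\leq e^{-2N\omega_N}$. Lemma~\ref{lem:rem}(ii) and \eqref{qnorm} then give $\|R_N\|_K\leq e^{-N\omega_N}$ for all large $N$ in the sequence. Hence, \eqref{dom} holds with $(L,\Lambda)=(N,N\omega_N)$.

\smallskip

\emph{Case 2: $a\notin\Omega_0$.} There are infinitely many $k$ such that $\log|\gamma_k|<-k\log^5k$. For such a $k$, assumed large, put $N:=\lceil k\log^2k\rceil$. Let $L$ be the first index for which $\log|\gamma_L|<-N\log^2N$. Then $1\leq L\leq k$ and $\delta_L\leq N\log^2N$. By \eqref{crude},
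\begin{equation}
\label{nuL}
\nu_L\leq Ck\log N\leq CN/\log N.
\end{equation}
Thus, \eqref{dom} will hold with $\Lambda=N$ once we show that $\|R_L\|_K\leq e^{-N}$.

First, the numbers $\gamma_j$ remain small up to $j=N$. Indeed, let $L\leq j\leq N$ and $\delta:=\delta_{j+1}\geq N\log^2N$. Choose $i\leq j$ with $\log|\gamma_i|=-\delta$. Since $\gamma_j=\gamma_i\beta_{i+1}\cdots\beta_j$, estimate \eqref{crude} gives
\begin{equation}
\label{small}
\log|\gamma_j|\leq-\delta+CN\log(2+N+\delta)\leq-\delta/2\leq-\tfrac12N\log^2N.
\end{equation}

Next, consider the polynomial $P:=p_Nq_L-p_Lq_N$, which has degree at most $2N$. By \eqref{det},
\[
P=q_Nq_L\sum_{j=L}^{N-1}\frac{\gamma_jw^{2j+1}}{q_jq_{j+1}}.
\]
The polynomials $q_1,\ldots,q_N$ have at most $N^2$ zeros in total. So, some circle $|w|=r$, $1\leq r\leq2$, stays at distance at least $1/(4N^2)$ from all of them. As $q_j(a)=1$, we have $|q_j|\geq(3N)^{-2N}$ on this circle for $j\leq N$. By \eqref{small} and the maximum principle,
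\[
\|P\|\leq\|q_N\|\,\|q_L\|e^{-N\log N}.
\]

Finally, $q_NR_L=q_LR_N+P$. Take a compact neighborhood $K_1\subset\Omega$ of $K$ and estimate $R_N$ on it by Lemma~\ref{lem:rem}(ii), applied with $K_1$ in place of $K$. Dividing by $q_N$ with the help of Lemma~\ref{lem:rem}(i), we get
\[
\|R_L\|_K\leq C^N\|q_L\|\big(\rho_N(K^*)+e^{-N\log N}\big)
\]
for a fixed compact set $K^*\subset\Omega$. Here $\|q_L\|\leq e^N$ by \eqref{qnorm} and \eqref{nuL}, while $\rho_N(K^*)^{1/N}\to0$. Hence, $\|R_L\|_K\leq e^{-N}$ for large $k$. \qed

\subsection{Proof of Corollary~\ref{cor:main}}

We may assume that $f$ is not rational. Let $\Omega$ be the complement of its poles, and let $K\subset\Omega\cap\{|z|\leq r_0\}$ be compact, where $r_0\geq1$.

For $r>2r_0$, denote by $u$ the Poisson integral of $\log^+|f|$ in $|z|<r$ and by $g_r(z,b)$ the Green function of this disk. Let $h$ be holomorphic in the disk and satisfy
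\[
-\log|h(z)|=u(z)+\sum_{|b|<r}g_r(z,b),
\]
where $b$ runs over the poles of $f$ with multiplicities. Then $|h|\leq1$. By the Poisson--Jensen formula, $hf$ is holomorphic and $|hf|\leq1$ as well.

The finitely many poles with $|b|\leq2r_0$ contribute at most $C\log r$ to the right-hand side on $K$. The other terms add up to a non-negative harmonic function in $|z|<2r_0$ whose value at the origin is at most $T(r,f)$. By Harnack's inequality,
\[
|h|\geq r^{-C}e^{-3T(r,f)} \quad \mbox{on} \quad K.
\]

For large $n$, choose $r=r_n$ so that $T(r_n,f)=n$. Then $r_n\to\infty$. Let $p$ and $q$ be the Taylor polynomials of degree $n$ of $hf$ and $h$ at the origin. They differ from these functions by at most $(r_0/r_n)^n$ on $K$. Therefore, for large $n$ we have $|q|\geq|h|/2$ on $K$ and
\[
\rho_n(K)\leq\|f-p/q\|_K\leq C(r_0/r_n)^nr_n^Ce^{3n}\leq r_n^{-n/2}.
\]

Thus, Condition~RA($\psi$) holds whenever $\psi(T(r,f))=o(\log r)$. For $\psi=\psi_1$ this is \eqref{growth}. For $\psi=\psi_2$ it follows from $\log T(r,f)=o(\log r/\log\log r)$. The corollary is now a consequence of Theorem~\ref{thm:main}. \qed

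\end{document}
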